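\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title[Vlasov--Poisson with diffuse walls]{Exponential relaxation for the
Vlasov--Poisson system with diffuse boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the repulsive Vlasov--Poisson system in a smooth bounded convex domain
of $\R^d$ $(d\ge2)$ whose wall is grounded and reflects particles diffusely at a
fixed temperature. There are no collisions and no external force. We prove that
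the Maxwell--Boltzmann equilibrium is exponentially stable, whatever its mass.
The initial datum is dominated by a multiple of the wall Maxwellian and is close
to equilibrium in $L^1$; it may be discontinuous and may vanish. We construct a
global solution and show that every solution relaxes at an exponential rate. The
proof rests on a change of variables from the velocity of an emitted particle to
the time and place of its next impact, which we carry out for a time dependent
field that is not Lipschitz.
\end{abstract}
\maketitle

\section{Introduction}

A gas without collisions can reach thermal equilibrium only through its contact
with the walls. For free transport with diffuse reflection, this mechanism is
well understood. Convergence to the wall Maxwellian goes back to \cite{AN}, and
Lods, Mokhtar-Kharroubi and Rudnicki \cite{LMR} proved the existence and the
asymptotic stability of invariant densities for a wide class of boundary
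operators. Slow particles rule out an exponential rate \cite{AG}; algebraic
rates are given in \cite{AG,KLT,BF,LM}.

Much less is known when the particles are charged and move in their own field.
Weak solutions with diffuse reflection are studied in \cite{Mi}. Ben Abdallah
and Dolbeault \cite{BD} used the decay of the free energy to analyse the
Vlasov--Poisson system in bounded domains. Their method identifies the long time
limit in some cases and gives no rate. The exponential stability results that we
know of rely on a further source of damping: collisions in \cite{CKL} (see also
\cite{CJ} for the stationary problem), or a dominant gravity together with
prescribed incoming data in \cite{Kim}. Diffuse walls under gravity are treated
in \cite{JK} for a given field. Whether the wall alone brings a plasma back to
equilibrium in dimension $d\ge2$ has, to our knowledge, remained open, even for
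small mass and small perturbations.

We answer this question for convex domains and for every value of the mass.
There are two parts in the argument:
\begin{enumerate}
\item we show that the entropy produced at the wall controls the oscillations of
the wall flux and the time derivative of the potential;
\item we show that the equilibrium field expels slow particles exponentially
fast, so that these two quantities control the whole solution.
\end{enumerate}

The system under study is
\begin{subequations}\label{VP}
\begin{equation}\label{VPa}
\partial_tf+v\cdot\nabla_xf-\nabla\phi\cdot\nabla_vf=0,\qquad
(x,v)\in\Omega\times\R^d,\qquad f|_{t=0}=f_0,
\end{equation}
where
\begin{equation}\label{VPb}
-\Delta\phi=\rho:=\int_{\R^d}f\,dv\quad\text{in }\Omega,\qquad
\phi=0\quad\text{on }\pO,
\end{equation}
with the boundary condition
\begin{equation}\label{VPc}
f=\M\,\langle f/\M\rangle\quad\text{on }\Gamma_-,\qquad
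\langle h\rangle(x):=\sqrt{2\pi}\int_{v\cdot n(x)>0}h(x,v)\M(v)\,v\cdot n(x)\,dv .
\end{equation}
\end{subequations}
Here $\Omega\subset\R^d$ is a bounded convex open set with $C^\infty$ boundary
and outward unit normal $n$,
\[
\Gamma_\pm=\{(x,v)\in\pO\times\R^d;\ \pm v\cdot n(x)>0\},\qquad
\M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}.
\]
Note that $\langle1\rangle=1$. For each mass $m>0$ there is exactly one steady
state of Maxwell--Boltzmann form \cite{GL},
\begin{equation}\label{equil}
f_*=a_*\M e^{-\phi_*},\qquad-\Delta\phi_*=\rho_*:=a_*e^{-\phi_*},\qquad
\phi_*|_{\pO}=0,\qquad\int_\Omega\rho_*=m .
\end{equation}

Our main result is Theorem \ref{main}. Given any $m>0$ and $\Lambda>0$, it
provides $\delta>0$ such that, whenever $f_0$ has mass $m$ and
\[
0\le f_0\le\Lambda\M,\qquad\|f_0-f_*\|_{L^1}\le\delta,
\]
problem \eqref{VP} has a global solution, and every solution satisfies
\[
\|f(t)-f_*\|_{L^1}+\|\nabla\phi(t)-\nabla\phi_*\|_{L^\infty}\le Ce^{-ct}
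\]
for some $C,c>0$. So the self-consistent field, however weak, turns the
algebraic decay of the neutral gas into an exponential one.

Our starting point is the idea behind the weak compactness theorem of
\cite[Theorem 5.1]{LMR}. A diffuse wall averages only in the velocity. However,
the flight from wall to wall preserves the flux measure, and the velocity at
emission can be traded for the point of the next impact. Averaging in velocity
then becomes averaging along the boundary. Related changes of variables are used
in the interior of the domain in \cite{Guo}.

For \eqref{VP} the flights depend on the solution, and a bounded density gives
only a log-Lipschitz field. The Jacobian of the change of variables is therefore
not bounded. We apply the change of variables to fast particles only, and we
prove that the flights with a large Jacobian contribute at most a small multiple
of the free energy (Proposition \ref{change}). This uses the Calder\'on--Zygmund
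bounds of Yudovich \cite{Yu}, integrated along trajectories in the spirit of
\cite{CDL,CJy}.

Fast particles also serve as a probe of the interior. They measure the X-ray
transform of $\partial_t\phi$, as in high velocity inverse scattering \cite{EW}.
The outcome is an inequality between the entropy production and the quantities
in (1) above (Theorem \ref{observ}), and this step is the reason why no
restriction on the mass is needed. For (2), we use a concavity property of
$\phi_*$, obtained by the method of Korevaar and Kennington \cite{Ko,Ke}. We
never differentiate $f$. Data of large amplitude that are small in an integral
norm were considered for the Boltzmann equation in \cite{DW}.

We do not prove uniqueness in our class of solutions, which is why the decay is
established for all of them. The rate $c$ is not explicit, and data far from
$f_*$ in $L^1$ are not covered.

Section \ref{s2} fixes the framework and the integration formulae. Section
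\ref{s3} contains the local existence theory and the free energy identity. The
main estimate is proved in Section \ref{s4}, and long flights are analysed in
Section \ref{s5}. Stability is deduced in Section \ref{s6}. The two geometric
ingredients are kept for the end: Appendix \ref{appA} deals with the flow of
fast particles and Appendix \ref{appB} with the equilibrium potential.

\section{Mathematical setting and integration formulae}\label{s2}

\subsection{Functional setting}
We fix $d\ge2$, $\Omega$ and $m>0$, and we set $p=d+1$. The norm of
$L^q(\Omega)$ is $\|\cdot\|_q$, and that of $L^2(\pO)$ is $\|\cdot\|_\partial$.
The symbol $\iint$ denotes the integral over $\Omega\times\R^d$. We write $d\pi$
for the surface measure of $\pO$, and $d\mu=|v\cdot n|\,d\pi\,dv$ on
$\Gamma_\pm$.

For functions $w$ vanishing on $\pO$ we use the elliptic estimates
\begin{equation}\label{CZ}
\|w\|_{W^{2,q}}\le Cq\|\Delta w\|_q,\qquad
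\|w\|_{W^{1,q}}\le C_q\|h\|_q\ \text{ if }\Delta w=\operatorname{div}h,
\qquad2\le q<\infty,
\end{equation}
where $C$ does not depend on $q$ \cite{Yu}. By elliptic regularity $\phi_*$ is
smooth on $\overline\Omega$ and analytic in $\Omega$. We put the origin at a
maximum point of $\phi_*$. Proposition \ref{concave} states that, for some
$c_*>0$,
\begin{equation}\label{virial}
x\cdot\nabla\phi_*(x)\le-c_*|x|^2\qquad\text{on }\overline\Omega .
\end{equation}

\begin{defi}
A potential $\phi\in C([0,T];C^1(\overline\Omega))$ is \emph{admissible}, with
constant $R$, if for every $t$ it vanishes on $\pO$ and satisfies
$0\le-\Delta\phi(t)\le R$ and $-\int_\Omega\Delta\phi(t)=m$.
\end{defi}

Such a potential is nonnegative. We extend the field $E=-\nabla\phi$ to $\R^d$
by reflection across $\pO$ and a cut-off, and we extend it in time as a constant
outside $[0,T]$. By \eqref{CZ} and Morrey's inequality, $E$ is bounded and
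log-Lipschitz in $x$. Hence the system
\[
X'=V,\qquad V'=E(t,X)
\]
has a unique flow $Z=(X,V)$. This flow depends continuously on the data and,
under uniform convergence, on the field. The derivative along the flow is
$\mathsf D=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v$.

\subsection{Flights and integration formulae}
Let $\Q=(t_0,t_1)\times\Omega\times\R^d$ and
\[
\partial_-\Q=(\{t_0\}\times\Omega\times\R^d)\cup((t_0,t_1)\times\Gamma_-),\quad
\partial_+\Q=(\{t_1\}\times\Omega\times\R^d)\cup((t_0,t_1)\times\Gamma_+).
\]
On these sets, $\nu$ is the measure $dx\,dv$ on the first part and $dt\,d\mu$ on
the second. A \emph{flight} is a maximal arc of a trajectory contained in $\Q$.
We label it by its starting point $z$, and $\xi(z)$ is its end point.

\begin{lemma}\label{flight}
Let $\phi$ be admissible. A flight that starts or ends on the wall does so
transversally, and $\xi$ depends continuously on $z\in\partial_-\Q$ and on the
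field. For every measurable $h\ge0$,
\begin{align}
\int_{\partial_+\Q}h\,d\nu&=\int_{\partial_-\Q}h(\xi(z))\,d\nu(z),\label{I1}\\
\int_{\Q}h\,dt\,dx\,dv&=\int_{\partial_-\Q}
\Big(\int_{\text{\rm flight of }z}h(t,Z(t))\,dt\Big)d\nu(z).\label{I2}
\end{align}
\end{lemma}

\begin{proof}
Half of the mass $-\Delta\phi$ lies in a compact subset of $\Omega$ depending
only on $R$ and $m$. The Poisson kernel is bounded below there, so
$E\cdot n\ge c>0$ on $\pO$. Let $b$ be the signed distance to $\pO$, negative in
$\Omega$. It is convex, and smooth near $\pO$. In a neighbourhood of $\pO$,
\[
(b\circ X)''=V\cdot\nabla^2b\,V+E\cdot\nabla b\ge c/2 .
\]
A strictly convex function that reaches $0$ from below does so with a nonzero
slope. This gives transversality, and the continuity of $\xi$ follows.

The same argument applies to the mollifications of $E$ in $x$. For these fields,
\eqref{I1} and \eqref{I2} are the classical forms of Liouville's theorem
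\cite{BP}. For continuous compactly supported $h$, both identities pass to the
limit by dominated convergence. This determines the measures on both sides.
\end{proof}

If $w$ is absolutely continuous along almost every flight and all terms are
integrable, we deduce Green's formula
\begin{equation}\label{green}
\int_{\partial_+\Q}w\,d\nu-\int_{\partial_-\Q}w\,d\nu
=\int_\Q\mathsf Dw\,dt\,dx\,dv .
\end{equation}

\subsection{Solutions}
Given an admissible $\phi$, a function $f_0$ and a function $B(t,x)$ on
$(0,T)\times\pO$, transport along the flights the values $f_0$ at $t=0$ and
$B\M$ on $\Gamma_-$. By Lemma \ref{flight}, this defines $f(t)$ almost
everywhere for each $t$, as well as the trace of $f$ on $(0,T)\times\Gamma_+$.

\begin{defi}\label{defsol}
This function $f$ solves the \emph{linear problem} for $(\phi,f_0)$ if
$B=\langle f/\M\rangle$ almost everywhere and if $f/\M$ is nonnegative and
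bounded, traces included. It is a \emph{solution} of \eqref{VP} on $[0,T]$ if,
in addition, \eqref{VPb} holds for every $t$. A global solution is a solution on
every $[0,T]$.
\end{defi}

By \eqref{green}, solutions satisfy \eqref{VP} in the weak sense. Throughout the
paper we write
\[
S=\partial_t\phi,\qquad\psi=\phi-\phi_*,\qquad j=\int_{\R^d}vf\,dv,\qquad
G=\frac{f}{\M e^{-\phi}} .
\]
If $S\in L^\infty(0,T;W^{1,p}(\Omega))$, then $S$ is H\"older continuous in $x$
and $\mathsf D(|v|^2/2+\phi)=S$. Since $\phi$ vanishes on the wall, the linear
problem becomes
\begin{equation}\label{eqG}
\mathsf DG=SG,\qquad G=B=\langle G\rangle\quad\text{on }\Gamma_- .
\end{equation}
The equilibrium corresponds to $G\equiv a_*$.

\section{General results on the nonlinear problem}\label{s3}

\subsection{Local existence}
All initial data are nonnegative and have mass $m$.

\begin{lemma}\label{cont}
Let $f$ solve the linear problem. Then $f(t)$ has mass $m$ for every $t$. The
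Dirichlet potential $\widetilde\phi$ of $\rho$ is admissible, and
\begin{equation}\label{eqS}
\Delta\partial_t\widetilde\phi=\operatorname{div}j,\qquad
\|\partial_t\widetilde\phi\|_{W^{1,q}}\le C_q\|j\|_q\qquad(2\le q<\infty).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{green} to $f\zeta(x)$ with $\zeta\in C^1(\overline\Omega)$. The
wall terms cancel by \eqref{VPc}, so
$\frac d{dt}\int\rho\zeta=\int j\cdot\nabla\zeta$. This gives conservation of
mass and, with \eqref{CZ}, gives \eqref{eqS}. Finally $\widetilde\phi$ is
bounded in $W^{2,p}$ and Lipschitz in time with values in $W^{1,p}$. It is
therefore continuous in time with values in $C^1(\overline\Omega)$.
\end{proof}

\begin{lemma}\label{linear}
Let $\phi$ be admissible with $S\in L^\infty(0,T;W^{1,p})$, and let
$G(0)\le A_0$. The linear problem has a unique solution, and
\begin{equation}\label{maxp}
G(t)\le A(t):=A_0\exp\int_0^t\|S(s)\|_\infty\,ds,
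\end{equation}
traces included.
\end{lemma}

\begin{proof}
The map $B\mapsto\langle f/\M\rangle$ is order preserving. Since
$\mathsf DG=SG$, it leaves invariant the set $\{0\le B(t,x)\le A(t)\}$. Its
iterates starting from $B=0$ increase to a fixed point, and the corresponding
solution satisfies \eqref{maxp}.

If $g$ is the difference of two solutions, then $\mathsf D|g|=0$, and
\eqref{VPc} gives $\int_{\Gamma_-}|g|\,d\mu\le\int_{\Gamma_+}|g|\,d\mu$. By
\eqref{green}, $g=0$.
\end{proof}

In particular, \eqref{eqG} and \eqref{maxp} hold for every solution of
\eqref{VP}.

\begin{propo}\label{local}
Let $\phi_0$ be the potential of $f_0$, and assume $f_0\le A_0\M e^{-\phi_0}$.
Then \eqref{VP} has a solution on $[0,T]$, where $T>0$ depends only on $A_0$ and
$\Omega$.
\end{propo}

\begin{proof}
Set $R=eA_0$. By \eqref{eqS}, there is $C_1$ such that $f\le R\M$ implies
$\|\partial_t\widetilde\phi\|_{W^{1,p}}\le C_1R$. Let $\mathcal K$ be the set of
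admissible potentials with constant $R$ such that $\phi(0)=\phi_0$ and
$\|S\|_{L^\infty(0,T;W^{1,p})}\le C_1R$. It is a nonempty convex compact subset
of $C([0,T];C^1(\overline\Omega))$. Choose $T$ so that
$\int_0^T\|S\|_\infty\le1$ on $\mathcal K$. By Lemmas \ref{cont} and
\ref{linear}, the map $\phi\mapsto\widetilde\phi$ sends $\mathcal K$ into
itself.

Let $\phi_k\to\phi$ in $\mathcal K$, and extract a subsequence along which
$B_k\rightharpoonup B$ weakly-$*$. Let $f$ be obtained by transporting
$(f_0,B)$ with the potential $\phi$. For continuous compactly supported $h$ and
$\Q=(0,t)\times\Omega\times\R^d$, Lemma \ref{flight} gives
\[
\int_{\partial_+\Q}f_kh\,d\nu=\int_{\partial_-\Q}f_k\,h\circ\xi_k\,d\nu
\longrightarrow\int_{\partial_-\Q}f\,h\circ\xi\,d\nu
=\int_{\partial_+\Q}fh\,d\nu .
\]
Thus $f_k(t)\rightharpoonup f(t)$ for every $t$, and the outgoing traces
converge weakly. All these functions are bounded by $R\M$, so the boundary
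condition passes to the limit. Hence $f$ is the unique solution of the linear
problem for $\phi$, and $\widetilde\phi_k\to\widetilde\phi$ by compactness of
$\mathcal K$. Schauder's theorem provides a fixed point.
\end{proof}

\subsection{The free energy}
From now on $f$ is a solution of \eqref{VP} such that
\begin{equation}\label{A}
G\le A
\end{equation}
on the time interval under consideration. The constants $c,C$ depend only on
$\Omega$, $m$ and $A$ unless a further dependence is indicated. Note that
$f\le A\M$, so that $\phi$, $\nabla\phi$ and $S$ are bounded by $C$. Define
\[
\F(t)=\iint f\log\frac f{f_*}+\frac12\|\nabla\psi\|_2^2 .
\]
The next lemma is the Darroz\`es--Guiraud inequality \cite{DG} for our system;
compare \cite{BD}.

\begin{lemma}\label{H}
The function $\F$ is absolutely continuous, and
\begin{equation}\label{diss}
\D:=-\F'\ge\frac1{2A}\int_{\Gamma_+}(G-B)^2\M\,d\mu .
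\end{equation}
\end{lemma}

\begin{proof}
The function $w=f\log G$ is bounded by $C\M$ and satisfies $\mathsf Dw=fS$.
Moreover $\iint fS=\frac d{dt}\frac12\|\nabla\phi\|_2^2$. Since the mass is
conserved, $\iint w-\frac12\|\nabla\phi\|_2^2$ differs from $\F$ by a constant.
By \eqref{green} and $B=\langle G\rangle$,
\[
\D=\int_{\Gamma_+}(G\log G-B\log B)\M\,d\mu
=\int_{\Gamma_+}\Big(G\log\frac GB-G+B\Big)\M\,d\mu .
\]
We conclude with the first of the elementary inequalities
\begin{equation}\label{elem}
\frac{(x-y)^2}{2\max(x,y)}\le x\log\frac xy-x+y\le\frac{(x-y)^2}y .\qedhere
\end{equation}
\end{proof}

\begin{lemma}\label{compare}
At each time (almost every time for the terms involving $S$),
\begin{gather}
\iint\frac{(f-f_*)^2}{\M}+\iint(G-a_*)^2\M+\|\Delta\psi\|_2^2+\|j\|_2^2
+\|S\|_{H^1}^2\le C\F,\label{c1}\\
\|\nabla\psi\|_\infty+\|S\|_\infty\le C\F^{1/p},\qquad
\F\le C\|f-f_*\|_{L^1},\label{c2}\\
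\F\le C\inf_{b\in\R}\iint(G-b)^2\M .\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
The first term of \eqref{c1} is bounded by \eqref{elem}. The bounds on
$\Delta\psi=\rho_*-\rho$, on $j$ and on $S$ follow from it and from \eqref{eqS}.
For the second term, use $G-a_*=(f-f_*)e^\phi/\M+a_*(e^\psi-1)$ and Poincar\'e's
inequality.

As $\rho$ and $j$ are bounded, $\|\rho-\rho_*\|_p^p+\|j\|_p^p\le C\F$. Since
$p>d$, \eqref{CZ} gives the first part of \eqref{c2}. By \eqref{elem} and
\eqref{CZ}, $\F\le C\iint(f-f_*)^2/\M$, which gives the second part.

For \eqref{c3}, let $g=b_0\M e^{-\phi}$ have mass $m$, so that
$b_0\ge m/|\Omega|$. The function $y=\log(f_*/g)$ equals $\psi$ up to a
constant. From $m=\int\rho_*e^{-y}\ge m-\int\rho_*y$ we get $\int\rho_*y\ge0$.
Therefore
\[
\iint f\log\frac fg\ge\iint f\log\frac f{f_*}+\int_\Omega(\rho-\rho_*)y
=\iint f\log\frac f{f_*}+\|\nabla\psi\|_2^2\ge\F .
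\]
By \eqref{elem}, the left side is at most $b_0^{-1}\iint(G-b_0)^2\M e^{-\phi}$.
As $b_0$ is the mean of $G$ for the measure $\M e^{-\phi}dx\,dv$, replacing
$G-b_0$ by $G-b$ can only increase this integral.
\end{proof}

\section{Control of the wall flux and of the field}\label{s4}

For a time interval $I$, let $b_I$ be the mean of $B$ on $I\times\pO$, and set
\[
\osc_IB=\int_I\|B-b_I\|_\partial^2\,dt,\qquad
\mathcal O(I)=\osc_IB+\int_I\|S\|_2^2\,dt .
\]
Let $J_0,\dots,J_k$ be intervals of the same length, each overlapping the next
one in half of its length. Comparing consecutive means on the overlaps and using
the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{chain}
\int_{J_k}\|B-b_{J_0}\|_\partial^2\,dt\le C(k+1)\sum_{i=0}^k\osc_{J_i}B
\end{equation}
with an absolute constant $C$. The main estimate of the paper is the following.

\begin{theo}\label{observ}
For every $\eta>0$ there are $\delta_\eta,C_\eta>0$ with the following property.
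If a solution satisfies \eqref{A} on $I=[t_0,t_0+2]$ and
$\F(t_0)\le\delta_\eta$, then
\[
\mathcal O(I)\le\eta\,\F(t_0)+C_\eta\big(\F(t_0)-\F(t_0+2)\big).
\]
\end{theo}

We split the proof into two lemmas. In both, $\ell$ is a small time scale, and
we look at particles with speed of order $1/\ell$.

\begin{lemma}\label{wall}
There is $\ell_0>0$ such that, for $\ell\le\ell_0$ and every interval $J$ of
length $4\ell$,
\[
\osc_JB\le C\ell^2\int_J\|S\|_2^2\,dt+C\ell^4\int_J\F\,dt+C_\ell\int_J\D\,dt .
\]
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the set of flights from wall to wall that take place during
$J$, last at most $2\ell$, and have initial speed at most $C_0/\ell$.
Proposition \ref{change} and \eqref{c1} give, for a suitable $C_0$,
\[
\osc_JB\le C\ell^{d+1}\int_{\mathcal G}|B(\xi(z))-B(z)|^2d\nu(z)
+C\ell^4\int_J\F\,dt .
\]
By \eqref{eqG}, along almost every such flight,
\[
|B(\xi(z))-B(z)|^2\le2|G-B|^2(\xi(z))+4A^2\ell\int S(t,X(t))^2dt .
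\]
The speed stays below $C/\ell$. By \eqref{I1} and \eqref{diss}, the integral of
the first term over $\mathcal G$ is at most $C_\ell\int_J\D$. By \eqref{I2},
that of the second is at most $C\ell^{1-d}\int_J\|S\|_2^2$.
\end{proof}

\begin{lemma}\label{field}
Theorem \ref{observ} holds with $\int_I\|S\|_2^2\,dt$ in place of
$\mathcal O(I)$.
\end{lemma}

\begin{proof}
We may take $I=[0,2]$. If the statement fails for some $\eta$, there are
solutions $f_k$ satisfying \eqref{A} such that
\[
\varepsilon_k^2:=\F_k(0)\le\frac1k,\qquad
\int_I\|S_k\|_2^2>\eta\,\varepsilon_k^2+k\int_I\D_k .
\]
By \eqref{c1}, $\varepsilon_k>0$ and $\varepsilon_k^{-2}\int_I\D_k\to0$.

$\bullet$ \emph{First step: compactness.} The sequence $j_k/\varepsilon_k$ is
bounded in $L^\infty(I;L^2)$. For $\zeta\in C_c^\infty(\Omega;\R^d)$, formula
\eqref{green} and the stationarity of $f_*$ give
\[
\frac d{dt}\int_\Omega j_k\cdot\zeta
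=\iint(f_k-f_*)\big(v\cdot(\nabla\zeta)v-\nabla\phi_k\cdot\zeta\big)
-\int_\Omega\rho_*\nabla\psi_k\cdot\zeta=O(\varepsilon_k).
\]
Along a subsequence, $j_k(t)/\varepsilon_k$ thus converges weakly in $L^2$ for
every $t$. The map $j\mapsto S$ given by \eqref{eqS} is compact in $L^2$. Hence
$S_k/\varepsilon_k\to S_\infty$ strongly in $L^2(I\times\Omega)$, where
\begin{equation}\label{Sinf}
S_\infty\in L^\infty(I;H_0^1(\Omega)),\qquad S_\infty\ne0 .
\end{equation}

$\bullet$ \emph{Second step: $G$ is almost a function of $t$ at high speed.} We
drop the index $k$ here and in the next step. Let $L$ be the diameter of
$\Omega$, let $\Sigma=\{L/\ell\le|v|\le2L/\ell\}$, and let $I'$ be a compact
subinterval of $(0,2)$. For $t\in[2i\ell,2(i+1)\ell)$ set
\[
J_i=[2(i-1)\ell,2(i+1)\ell],\qquad b(t)=b_{J_i}.
\]
If $\ell$ is small, the intervals $J_i$ arising from $t\in I'$ lie in $I$.
Moreover, a particle with velocity in $\Sigma$ at such a time $t$ left the wall
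less than $2\ell$ earlier, hence during $J_i$, with speed at most $C/\ell$. Thus
\[
|G-b(t)|^2\le2|B(\text{emission})-b_{J_i}|^2+C\ell\int S^2ds,
\]
where the last integral is taken along this part of the flight. We integrate by
means of \eqref{I2}. The flux measure of $\{|v|\le C/\ell\}$ at a point of the
wall is $C\ell^{-d-1}$. Using Lemma \ref{wall} and \eqref{c1}, we get
\begin{equation}\label{shell}
\begin{split}
\ell^d\int_{I'}\int_{\Omega\times\Sigma}|G-b(t)|^2
&\le C\sum_i\osc_{J_i}B+C\ell^2\int_I\|S\|_2^2\\
&\le C\ell^2\varepsilon^2+C_\ell\int_I\D .
\end{split}
\end{equation}

$\bullet$ \emph{Third step: testing along lines.} Fix a nonzero function
$\sigma\ge0$ in $C_c^\infty(L,2L)$. For $g\in C_c^\infty(\R^d)$ define
\[
\Theta(x,w)=\sigma(|w|)\int_\R g\Big(x+s\frac w{|w|}\Big)ds,\qquad
q(x)=\int_{\R^d}\Theta(x,w)\,dw .
\]
The function $\Theta$ is smooth, even in $w$, and satisfies
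$w\cdot\nabla_x\Theta=0$. Also $q$ is a fixed positive multiple of
$g*|x|^{1-d}$. Convolution with $|x|^{1-d}$ is injective on compactly supported
$L^2$ functions, as the Fourier transform shows. So the functions $q$ form a
dense subspace of $L^2(\Omega)$, and those with $\int_\Omega q=0$ are dense
among the functions of mean zero.

Choose $g$ with $\int_\Omega q=0$ and $\chi\in C_c^\infty(0,2)$. Set
$\theta=\chi(t)\ell^d\Theta(x,\ell v)$. Then
\[
\mathsf D\theta=\chi'\ell^d\Theta-\chi\ell^{d+1}\nabla\phi\cdot\nabla_w\Theta .
\]
This function is supported in $v\in\Sigma$, it is bounded by
$C_{\chi,g}\ell^d$, and $\iint\mathsf D\theta=0$ at each time. Since $\theta$ is
even in $v$, we also have
$\int_{\Gamma_-}B\theta\,d\mu=\int_{\Gamma_+}B\theta\,d\mu$. Hence
\eqref{green}, applied to $G\theta$, reads
\[
\int_I\iint SG\theta+\int_I\iint(G-b(t))\mathsf D\theta
=\int_I\int_{\Gamma_+}(G-B)\theta\,d\mu .
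\]
By \eqref{c1}, replacing $SG$ by $a_*S$ in the first term costs at most
$C_\ell\varepsilon^2$. We bound the second term by \eqref{shell}, with
$I'\supset\operatorname{supp}\chi$, and the right side by \eqref{diss}. With
constants that depend on $\chi$ and $g$,
\[
a_*\Big|\int_I\int_\Omega S\chi q\Big|
\le C\ell\varepsilon+C_\ell\Big(\int_I\D\Big)^{1/2}+C_\ell\varepsilon^2 .
\]

$\bullet$ \emph{Fourth step: conclusion.} Divide by $\varepsilon=\varepsilon_k$,
let $k\to\infty$, and then let $\ell\to0$. We find
$\int_I\int_\Omega S_\infty\chi q=0$ for all $\chi$ and $q$ as above. So
$S_\infty(t,\cdot)$ is constant for almost every $t$. It belongs to $H_0^1$, so
it vanishes. This contradicts \eqref{Sinf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{observ}]
Let $\ell=1/N\le\ell_0$. Cover $I$ by the intervals
$J_i=t_0+[2i\ell,(2i+4)\ell]$, $0\le i\le N-2$. Summing \eqref{chain} over $k$
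and using Lemma \ref{wall},
\[
\osc_IB\le CN^2\sum_i\osc_{J_i}B
\le C\int_I\|S\|_2^2+C\ell^2\F(t_0)+C_\ell\int_I\D .
\]
Fix $\ell$ with $C\ell^2\le\eta/2$, and apply Lemma \ref{field} with
$\eta/(2C+2)$ in place of $\eta$.
\end{proof}

\section{Long flights}\label{s5}

It remains to recover the free energy from the quantities $\mathcal O(I)$. The
difficulty comes from particles that have not seen the wall for a long time.

\begin{lemma}\label{escape}
There is $\kappa>0$ with the following property. Assume that a trajectory stays
in $\Omega$ during $(s_0,s_1)$, where $s_1-s_0\ge1$, and that
$\|\nabla\psi\|_\infty\le\omega$ during this time. Then $|V|\le C$ on
$[s_0,s_1]$, and at the midpoint $\bar s=(s_0+s_1)/2$,
\[
|Z(\bar s)|^2\le C\big(e^{-\kappa(s_1-s_0)}+\omega^2\big).
\]
\end{lemma}

\begin{proof}
Since $E$ is bounded, a particle with large speed leaves $\Omega$ within half a
unit of time, both forward and backward. This gives $|V|\le C$.

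Let $g=X\cdot V$, so that $|g|\le C$. By \eqref{virial}, there are $\kappa>0$
and $C_1$ such that
\[
g'\ge|V|^2+c_*|X|^2-\omega|X|\ge\kappa|Z|^2-2\kappa C_1\omega^2
\ge2\kappa(|g|-C_1\omega^2).
\]
Hence $e^{-2\kappa s}(g-C_1\omega^2)$ and $e^{2\kappa s}(g+C_1\omega^2)$ are
nondecreasing, and
\[
-C_1\omega^2-Ce^{-2\kappa(s-s_0)}\le g(s)\le C_1\omega^2+Ce^{-2\kappa(s_1-s)} .
\]
It follows that
\[
\kappa\int_{\bar s-1/2}^{\bar s+1/2}|Z|^2
\le g(\bar s+\tfrac12)-g(\bar s-\tfrac12)+C\omega^2
\le C\big(e^{-\kappa(s_1-s_0)}+\omega^2\big).
\]
Finally $|Z'|\le C(|Z|+\omega)$, because $\nabla\phi_*(0)=0$. Gronwall's lemma
turns this integral bound into the bound at $\bar s$.
\end{proof}

\begin{propo}\label{tail}
Let \eqref{A} hold on $[0,t]$, and let $K$ be an integer with $1\le K\le t-1$.
Set
\[
I_i=[t-i-2,t-i],\qquad\omega=\F(t-K)^{1/p},\qquad
\gamma_k=e^{-\kappa k}+(k+1)\omega .
\]
Then
\[
\F(t)\le C\sum_{k=0}^{K-1}(k+1)\gamma_k\sum_{i=0}^k\mathcal O(I_i)
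+C\big(e^{-\kappa K}+\omega^2\big)^d .
\]
\end{propo}

\begin{proof}
By \eqref{c2} and the monotonicity of $\F$, we have
$\|\nabla\psi\|_\infty\le C\omega$ on $[t-K,t]$, and $\omega\le C$. We use
\eqref{c3} with $b=b_{I_0}$. For $k<K$, let $\mathcal A_k$ be the set of
$(x,v)$ whose flight at time $t$ left the wall during $(t-k-1,t-k]$. Let
$\mathcal A_K$ be the rest of $\Omega\times\R^d$.

By Lemma \ref{escape}, the flow maps $\mathcal A_K$ at time $t-K/2$ into a ball
of $\R^{2d}$ with squared radius $C(e^{-\kappa K}+\omega^2)$. The flow preserves
volume by \eqref{I1}, and $|G-b|\le A$. So $\mathcal A_K$ contributes at most
$C(e^{-\kappa K}+\omega^2)^d$.

Let $k<K$. On $\mathcal A_k$, by \eqref{eqG},
\begin{equation}\label{repr}
|G(t)-b|^2\le2|B(\text{emission})-b|^2+2A^2(k+1)\int S(s,X(s))^2ds,
\end{equation}
where the integral runs from the emission time to $t$.

Assume $k\ge1$, and consider $H=|V|^2/2+\phi_*(X)$ along such a flight. We have
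$|H'|=|V\cdot\nabla\psi|\le C\omega$. At the midpoint of the time interval
between emission and $t$, Lemma \ref{escape} gives
$|H-\phi_*(0)|\le C(e^{-\kappa k}+\omega^2)$. Therefore
\[
|V|\le C,\qquad\big|\,|V|^2/2+\phi_*(X)-\phi_*(0)\big|\le C\gamma_k
\]
on this whole interval. For any fixed position $X\in\overline\Omega$, these
conditions confine $V$ to a set of measure at most $C\gamma_k$, since $d\ge2$.
We integrate \eqref{repr} and use \eqref{I1} to transport each term back to the
time at which it is evaluated. This yields
\[
\int_{\mathcal A_k}(G(t)-b)^2\M\le C\gamma_k\int_{t-k-1}^{t-k}\|B-b\|_\partial^2
+C(k+1)\gamma_k\int_{t-k-1}^t\|S\|_2^2 .
\]
The same bound holds for $k=0$. Indeed $\gamma_0\ge1$, and $\M(V)$ varies by a
bounded factor in unit time because $\mathsf D(|v|^2/2+\phi)=S$. We conclude
with \eqref{chain}, applied to $I_0,\dots,I_k$.
\end{proof}

\section{Asymptotic stability}\label{s6}

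We first prove the decay under the bound \eqref{A}, and then remove this bound.

\begin{propo}\label{decay}
For every $A$ there are $\delta_0,\lambda>0$ such that any solution with
$G\le A$ on $[0,T]$ and $\F(0)\le\delta_0$ satisfies $\F(t)\le e^{-\lambda t}$
on $[0,T]$.
\end{propo}

\begin{proof}
We shall choose $\eta$, then $\lambda\le\kappa/(10p)$, and then
$\delta_0\le\min(\delta_\eta,e^{-\kappa})$. The constants $C$ below do not
depend on these choices.

If the conclusion fails, let $t$ be the first time at which
$\F(t)=e^{-\lambda t}$, and call this value $\varepsilon$. Then
$\varepsilon\le\delta_0$ and
\begin{equation}\label{first}
\varepsilon\le\F(t-s)\le\varepsilon e^{\lambda s},\qquad0\le s\le t .
\end{equation}
Let $K=\lceil\kappa^{-1}\log(1/\varepsilon)\rceil$. Since
$t=\lambda^{-1}\log(1/\varepsilon)$, we have $K+1\le t$. With the notation of
Proposition \ref{tail},
\[
e^{-\kappa K}\le\varepsilon,\qquad e^{\lambda K}\le C\varepsilon^{-1/(10p)},
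\qquad\omega\le C\varepsilon^{9/(10p)} .
\]
As $2d/p\ge4/3$, the last term in Proposition \ref{tail} is at most
$C\varepsilon^{6/5}$. Theorem \ref{observ} and \eqref{first} give
\[
\mathcal O(I_i)\le\varepsilon e^{\lambda(i+2)}\big(\eta+C_\eta\lambda(i+2)\big).
\]
Moreover,
\[
\sum_{k<K}(k+1)^3\gamma_ke^{\lambda k}\le C+CK^5\omega e^{\lambda K}
\le C+CK^5\varepsilon^{4/(5p)}\le C .
\]
Proposition \ref{tail} therefore yields
\[
\varepsilon\le C(\eta+C_\eta\lambda)\varepsilon+C\varepsilon^{6/5} .
\]
This is impossible if $C\eta$, $CC_\eta\lambda$ and $C\delta_0^{1/5}$ are all at
most $1/4$.
\end{proof}

\begin{theo}\label{main}
Let $d\ge2$, let $\Omega\subset\R^d$ be a bounded convex open set with
$C^\infty$ boundary, and let $m>0$ and $\Lambda>0$. There are
$\delta,\lambda,C>0$ such that the following holds whenever
\[
0\le f_0\le\Lambda\M,\qquad\iint f_0=m,\qquad\|f_0-f_*\|_{L^1}\le\delta .
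\]
\begin{enumerate}
\item Problem \eqref{VP} has a global solution in the sense of Definition
\ref{defsol}.
\item Every solution, on any interval $[0,T]$, satisfies $f\le C\M$ and
$\F(t)\le\min\{\F(0),e^{-\lambda t}\}$. Moreover,
\[
\|f(t)-f_*\|_{L^1}+\|\nabla\phi(t)-\nabla\phi_*\|_\infty
\le C\Big(\|f_0-f_*\|_{L^1}\,e^{-\lambda t}\Big)^{\frac1{2(d+1)}} .
\]
\end{enumerate}
\end{theo}

\begin{proof}
We have $G(0)\le A_0$, where $A_0$ depends only on $\Lambda$ and $\Omega$. Let
$A=eA_0$, and let $\delta_0,\lambda$ be given by Proposition \ref{decay}. By
\eqref{c2}, $\F(0)\le C\delta\le\delta_0$ if $\delta$ is small.

Consider a solution on $[0,T]$. Let $T'\le T$ be the largest time such that
$\int_0^{T'}\|S\|_\infty\le1$. By \eqref{maxp}, $G\le A$ on $[0,T']$.
Proposition \ref{decay} and Lemma \ref{H} give
\[
\F(t)\le\min\{\F(0),e^{-\lambda t}\}\le(C\delta e^{-\lambda t})^{1/2}
\qquad\text{on }[0,T'] .
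\]
By \eqref{c2},
\[
\int_0^{T'}\|S\|_\infty\,dt\le C\lambda^{-1}\delta^{1/(2p)}\le\tfrac12
\]
for small $\delta$. Hence $T'=T$. Together with \eqref{c1} and \eqref{c2}, this
proves (2).

In particular, every solution satisfies $G\le A$ at its final time. By
Proposition \ref{local}, it can be continued for a time depending only on $A$
and $\Omega$. Repeating this step proves (1).
\end{proof}

\appendix
\section{About the flow of fast particles}\label{appA}

This appendix contains the change of variables used in Lemma \ref{wall}. It
plays the role that the transversality of the free ballistic flow plays in
\cite[Appendix A]{LMR}.

\begin{propo}\label{change}
Let $\phi$ be admissible with constant $R$. There are $\ell_0,C_0,C>0$,
depending only on $R$, $m$ and $\Omega$, with the following property. Let
$\ell\le\ell_0$, and let $J\subset[0,T]$ be a closed interval of length $4\ell$.
Let $\mathcal G$ be the set of flights from wall to wall that take place during
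$J$, last at most $2\ell$, and have initial speed at most $C_0/\ell$. Then, for
every $B\in L^\infty(J\times\pO)$,
\[
\osc_JB\le C\ell^{d+1}\int_{\mathcal G}|B(\xi(z))-B(z)|^2d\nu(z)
+C\ell^4\|B\|_{L^\infty}^2\int_J\|\Delta\psi\|_2^2\,dt .
\]
\end{propo}

\begin{proof}
Choose $r>0$ such that $\{|x|<2r\}\subset\Omega$. Let $\mathcal P$ be the set of
$(s,y,t,x)\in(J\times\pO)^2$ such that $\ell<t-s<2\ell$ and the segment $[y,x]$
meets $\{|x|<r\}$. Put $U(s,y,t,x)=|B(t,x)-B(s,y)|^2$.

$\bullet$ \emph{First step: a Poincar\'e inequality.} We claim that
\begin{equation}\label{poinc}
\osc_JB\le\frac C\ell\int_{\mathcal P}U\,ds\,d\pi(y)\,dt\,d\pi(x).
\end{equation}
By scaling in time, we may assume $\ell=1$. The symmetrization of $\mathcal P$
is an open relation on the compact connected set $J\times\pO$, and each point is
related to some other point. So each point has an open neighbourhood $W$ all of
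whose points are related to all points of some nonempty open set $W'$. By
Jensen's inequality, the squared $L^2(W)$ distance from $B$ to its mean on $W'$
is at most $C\int_{\mathcal P}U$. Finitely many sets $W$ cover $J\times\pO$.
Comparing the constants on their overlaps, and using connectedness, gives
\eqref{poinc}.

In the next two steps we replace $E$ by a mollification in $x$, and all
constants are independent of the mollification. By \eqref{CZ} and the
boundedness of $\Delta\psi$, we can write
\begin{equation}\label{h}
|\nabla E|\le C+h(t,x),\qquad h\ge0,\qquad
\|h(t)\|_q^q\le(Cq)^q\|\Delta\psi(t)\|_2^2\quad(q\ge2).
\end{equation}

$\bullet$ \emph{Second step: every pair in $\mathcal P$ is joined by a flight.}
Fix $(s,y,t,x)\in\mathcal P$. Let $X(\cdot\,;w)$ be the trajectory leaving $y$
at time $s$ with velocity $w$. The continuous map
\[
w\longmapsto w-\frac{X(t;w)-x}{t-s}
\]
has bounded range, because $E$ is bounded. By Brouwer's theorem, $X(t;w)=x$ for
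some $w$.

Consider any such trajectory, and let $\alpha=(\tau-s)/(t-s)$. Since $|X''|\le C$,
\[
|X(\tau)-(1-\alpha)y-\alpha x|\le C\ell^2\alpha(1-\alpha),\qquad
\Big|V(\tau)-\frac{x-y}{t-s}\Big|\le C\ell .
\]
The distance to $\pO$ is concave on $[y,x]$ and exceeds $r$ at some point of
this segment. At $(1-\alpha)y+\alpha x$ it is therefore at least
$r\min(\alpha,1-\alpha)$. For the same reason $(x-y)\cdot n(x)\ge r$ and
$(y-x)\cdot n(y)\ge r$. So, for small $\ell$, the trajectory stays in $\Omega$
during $(s,t)$, and
\begin{equation}\label{transv}
|V|\le\frac{C_0}\ell,\qquad-w\cdot n(y)\ge\frac c\ell,\qquad
V(t)\cdot n(x)\ge\frac c\ell .
\end{equation}
Let $\mathcal G'\subset\mathcal G$ be the set of flights whose end points form
an element of $\mathcal P$.

$\bullet$ \emph{Third step: the Jacobian.} Fix $(s,y)$. On $\mathcal G'$, the
map $w\mapsto(t,x)$ giving the next impact is $C^1$ by \eqref{transv}. By the
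second step, its image is the whole section of $\mathcal P$. Let
$Y=\partial_wX$. Differentiating $X(t(w);w)=x(w)$ gives $Y\,dw=dx-V\,dt$. The
linear map $(t',x')\mapsto x'-Vt'$ from $\R\times T_x\pO$ to $\R^d$ has
determinant $\pm V\cdot n(x)$. The Jacobian of $w\mapsto(t,x)$ is therefore
\[
\frac{|\det Y(t)|}{V(t)\cdot n(x)} .
\]
Now $Y''=(\nabla E)Y$, with $Y(s)=0$ and $Y'(s)=\mathrm{Id}$. Hence
$g(\tau)=|Y(\tau)|/(\tau-s)$ satisfies
$g(\tau)\le1+2\ell\int_s^\tau|\nabla E|\,g$. By Gronwall's lemma and \eqref{h},
\[
|\det Y(t)|\le C\ell^de^{u},\qquad u:=2d\ell\int_s^th(\tau,X(\tau))\,d\tau .
\]
The area formula and \eqref{transv} give
\[
\int_{\mathcal P}U\le C\ell^{d+2}\int_{\mathcal G'}Ue^u\,d\nu .
\]

Let $\Psi(u)=e^u-1-u$. This function is convex and increasing on $[0,\infty)$,
and $e^u\le2+2\Psi(u)$. Since $\ell<t-s<2\ell$, Jensen's inequality gives
$\Psi(u)\le\ell^{-1}\int_s^t\Psi(4d\ell^2h)\,d\tau$. By \eqref{I2},
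\eqref{transv} and \eqref{h}, for small $\ell$,
\begin{align*}
\ell^{d+1}\int_{\mathcal G'}\Psi(u)\,d\nu
&\le C\int_J\int_\Omega\Psi(4d\ell^2h)\,dx\,d\tau\\
&\le C\sum_{q\ge2}\frac{(C\ell^2q)^q}{q!}\int_J\|\Delta\psi\|_2^2
\le C\ell^4\int_J\|\Delta\psi\|_2^2 .
\end{align*}
As $U\le4\|B\|_{L^\infty}^2$, these bounds and \eqref{poinc} prove the
proposition for the mollified field.

$\bullet$ \emph{Fourth step: removing the mollification.} First let $B$ be
continuous. By Lemma \ref{flight}, the end points of the flights converge as the
mollification is removed. The conditions defining $\mathcal G$ are closed, and
the starting points lie in a fixed set of finite measure. The reverse Fatou
lemma gives the inequality for the original field.

A bounded measurable $B$ is an almost everywhere limit of continuous functions
with the same bound. By \eqref{I1}, the convergence also holds at the end point
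of almost every flight. Dominated convergence completes the proof.
\end{proof}

\section{About the equilibrium potential}\label{appB}

The first step below is the concavity maximum principle of \cite{Ko,Ke}, with a
change of unknown of the type studied in \cite{BMS}. The second is a simple
substitute for a constant rank theorem such as that of \cite{CF}. We give the
details for completeness.

\begin{propo}\label{concave}
Let the origin be a maximum point of $\phi_*$. Then \eqref{virial} holds for
some $c_*>0$.
\end{propo}

\begin{proof}
Define $u\ge0$ by $\phi_*=2\log\cosh u$. This function is continuous on
$\overline\Omega$, analytic and positive in $\Omega$, and zero on $\pO$. By
Hopf's lemma, $u\ge c\,\operatorname{dist}(\cdot,\pO)^{1/2}$. Equation
\eqref{equil} becomes
\begin{equation}\label{equ}
\Delta u=-\frac{a_*+2|\nabla u|^2}{\sinh2u} .
\end{equation}

$\bullet$ \emph{First step: $u$ is concave.} Otherwise
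$\frac12(u(x)+u(y))-u(\frac{x+y}2)$ has a positive maximum on
$\overline\Omega\times\overline\Omega$, attained at some $(x,y)$. At least one
of $x,y$ lies in $\Omega$, hence so does $z=(x+y)/2$. If $x\in\pO$, moving $x$
inward by a small distance $s$ increases $u(x)$ by at least $c\sqrt s$ and
changes $u(z)$ by $O(s)$, which is impossible. So $x,y,z$ all lie in $\Omega$,
and $\nabla u(x)=\nabla u(y)=\nabla u(z)$.

Let $\alpha=\sinh2u(x)$ and $\beta=\sinh2u(y)$. Take the second derivative in
the directions $(\alpha e_i,\beta e_i)$ and sum over $i$. This gives
\[
\frac{\alpha^2}2\Delta u(x)+\frac{\beta^2}2\Delta u(y)
-\Big(\frac{\alpha+\beta}2\Big)^2\Delta u(z)\le0 .
\]
By \eqref{equ}, this means $(\alpha+\beta)/2\le\sinh2u(z)$. But $\sinh$ is
convex and increasing on $[0,\infty)$, so
$(\alpha+\beta)/2\ge\sinh(u(x)+u(y))>\sinh2u(z)$. This is a contradiction.

$\bullet$ \emph{Second step: $\nabla^2u(0)$ is negative definite.} Suppose that
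$w=-\partial_e^2u$ vanishes at $0$ for some unit vector $e$. The function $w$ is
nonnegative and analytic. It is not identically zero, for then $u$ would be a
positive constant on the chord of $\Omega$ through $0$ in the direction $e$. Let
$w_k$ be its first nonzero homogeneous Taylor term, of degree $k\ge1$.

Since $\nabla^2u\le0$, we have $|\nabla\partial_eu|^2\le Cw=O(|x|^k)$ near $0$.
As $\partial_eu(0)=0$, also $(\partial_eu)^2=O(|x|^k)$. Differentiating
\eqref{equ} twice in the direction $e$, we get
\[
|\Delta w|\le C\big(w+|\nabla w|+(\partial_eu)^2+|\nabla\partial_eu|^2\big)
=O(|x|^{k-1}).
\]
So $w_k$ is harmonic. It is nonnegative and vanishes at $0$, hence it is zero by
the mean value property. This is a contradiction.

$\bullet$ \emph{Third step.} By the two previous steps,
$x\cdot\nabla u(x)\le u(x)-u(0)\le-c|x|^2$ in $\Omega$. Since
$\nabla\phi_*=2\tanh u\,\nabla u$, this proves \eqref{virial} on compact subsets
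of $\Omega$. On $\pO$ we have
$x\cdot\nabla\phi_*=(x\cdot n)\,\partial_n\phi_*<0$ by Hopf's lemma. By
continuity, \eqref{virial} also holds near $\pO$.
\end{proof}

\end{document}
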